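# The cohomology ring of the small quantum group at small and even roots of unity

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra with Coxeter number $\mathbf h$ and nilpotent cone $\mathcal N$. Let $\zeta$ be a root of unity, and let $\ell\ge2$ be the order of $\zeta^2$. We consider two settings.

- **(O)** $\zeta$ has odd order $\ell$, prime to 3 in type $G_2$. Here $u=u_\zeta(\mathfrak g)$ is Lusztig's Hopf algebra of dimension $\ell^{\dim\mathfrak g}$, and $G$ is the simply connected group of $\mathfrak g$.
- **(E)** $\mathfrak g$ is simply laced and $\zeta$ has order $2\ell$. Here $u$ is the modular small quantum group of [AG, Ne], a quasi-Hopf algebra, and $G$ is the adjoint group.

The problem is to determine the graded $G$-algebra $A=H^\bullet(u,\mathbb C)$.

**Previous results.** Ginzburg and Kumar [GK] proved that $A\cong\mathbb C[\mathcal N]$ for odd $\ell>\mathbf h$. The best result I know for $\ell\le\mathbf h$ is the main theorem of Bendel, Nakano, Parshall and Pillen [BNPP]. It assumes (O) and that $\ell$ is not a bad prime. It determines $A$ as a $G$-module, and also as an algebra outside the cases in item 2 below. Finite generation was extended to many pointed Hopf algebras in [MPSW].

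The method of [BNPP] needs the roots with $\ell\mid\langle\rho,\alpha^\vee\rangle$ to form a Levi subsystem. This fails at bad primes and at many even orders. The following cases are not settled there:

1. the bad primes, namely $\ell=3$ in $F_4,E_6,E_7,E_8$ and $\ell=5$ in $E_8$;
2. the algebra structure for $\mathfrak{sl}_n$ with $\ell\mid n$, for $E_6$ with $\ell=9$, and for $B_n,C_n$ with $\ell=3$;
3. roots of unity of even order.

**New results.** Shan, Yan and Zhao [SYZ] define the *cyclotomic level* of $e\in\mathcal N$ as $\mathrm{cl}(e)=a+1$. Here $2a$ is the highest weight of an $\mathfrak{sl}_2$-triple through $e$ on a Bala–Carter Levi subalgebra. The set
$$\{e:\mathrm{cl}(e)\le\ell\}=\{e:(\operatorname{ad}e)^{2\ell}=0\}$$
is the closure of one orbit $\mathbb O(\ell)$ ([SYZ, §2.1], using [UGA]).

Their key idea, aimed at vertex algebras, is that this orbit governs the block of the affine weight $\ell\Lambda_0+\rho$. The same weight labels the linkage class of the trivial module of the quantum group. This leads to the following answer.

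**Theorem A.** *Assume (O) or (E). Then $H^{\rm odd}(u,\mathbb C)=0$, and there is an isomorphism of graded $G$-algebras*
$$H^{2\bullet}(u,\mathbb C)\cong\mathbb C[\widetilde{\mathbb O}(\ell)].$$
*Here $\widetilde{\mathbb O}(\ell)=\mathbb O(\ell)$, except in setting (O) for $\mathfrak{sl}_n$ with $\ell\mid n$ and for $E_6$ with $\ell\in\{3,9\}$. In those cases it is the universal cover of $\mathbb O(\ell)$, of degree $\ell$ and $3$ respectively.*

This settles items 1 and 2, and settles item 3 in simply laced types. The orbits at bad primes are all rigid:

| $(\mathfrak g,\ell)$ | $(F_4,3)$ | $(E_6,3)$, $(E_7,3)$ | $(E_8,3)$ | $(E_8,5)$ |
|---|---|---|---|---|
| $\mathbb O(\ell)$ | $\tilde A_2+A_1$ | $2A_2+A_1$ | $2A_2+2A_1$ | $A_4+A_3$ |

**Theorem B.** *Assume (O) or (E). The category of weight-graded $u$-modules is Koszul. Every indecomposable projective in the principal block of $u$ has Loewy length $\dim\mathbb O(\ell)+1$.*

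Koszulity was known for regular blocks with $\ell>\mathbf h$, by [AJS] and Lusztig's character formula. Our proof does not use that formula.

Even orders in non-simply-laced types, and $3\mid\ell$ in $G_2$, are not treated. The main external input is the factorizable sheaf theorem stated in §3. In the generality needed, it is taken from the preprint [GL].

## 2. Standard facts on quantum groups

Let $Q\subset X$ be the root and weight lattices, with $(\alpha,\alpha)=2$ for short roots. Let $T\subset B\subset G$ be a maximal torus and the positive Borel subgroup. The character lattice $Y$ of $T$ is $X$ in (O) and $Q$ in (E).

Let $U$ be Lusztig's divided power algebra and $U^{\ge}$ its Borel part. Their modules are taken to be $X$-graded and locally finite. We use the following facts.

**(Q1)** [An, RH]. $U$-modules form a highest weight category. The Weyl modules $\Delta(\lambda)$ have Weyl's characters, and $\mathbb C=\Delta(0)=\nabla(0)$. Restriction to $U^{\ge}$ is an isomorphism on Ext groups.

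**(Q2)** [Lu, AG, Ne]. Quantum Frobenius is a tensor functor $V\mapsto V^{\rm Fr}$ from $G$-modules to $U$-modules, and likewise from $B$-modules to $U^{\ge}$-modules. It multiplies weights by $\ell$. The element $E_i$ acts by zero, and $E_i^{(\ell)}$ acts by $e_i$ up to nonzero scalars on weight spaces. The category of $u$-modules is the de-equivariantization, so
$$\operatorname{Ext}_u^\bullet(M,N)=\operatorname{Ext}^\bullet_U(M,N\otimes\mathbb C[G]^{\rm Fr}),\qquad \operatorname{Ext}^\bullet_U(M,N\otimes V^{\rm Fr})=(\operatorname{Ext}^\bullet_u(M,N)\otimes V)^G.$$
Every simple $u$-module is a summand of the restriction of a finite-dimensional $U$-module. As in any finite tensor category, $A$ is graded commutative and acts graded-centrally on Ext groups. By (Q1), $A^G=\mathbb C$.

**(Q3)** [AJS, AG, Ne]. Let $\mathcal C$ be the category of finite-dimensional $X$-graded modules over the small quantum group. It has simple modules $L(\lambda)$, baby Verma modules $Z(\lambda)$, and a duality fixing the simples. The dual $Z'(\lambda)$ of $Z(\lambda)$ satisfies $\operatorname{Ext}^\bullet(Z(\lambda),Z'(\mu))=\delta_{\lambda\mu}\mathbb C$. Projectives and injectives coincide, and they have both $Z$- and $Z'$-filtrations. The forgetful functor preserves simples and projective covers, reaches all simples, and satisfies
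$$\operatorname{Ext}_u^\bullet(M,N)=\bigoplus_{\nu\in Y}\operatorname{Ext}^\bullet_{\mathcal C}(M,N\otimes\mathbb C_{\ell\nu}).$$

**(Q4)** [DK]. The PBW monomials without divided powers span an algebra over $\mathbb C[q]_{(q-\zeta)}$. Its specialization $\mathcal U^+$ at $\zeta$ is an iterated Ore extension, so it has finite global dimension. The elements $E_\beta^\ell$, for $\beta>0$, commute with weight vectors up to sign. The map $\mathcal U^+\to U$ has image $u^+=\mathcal U^+/(E_\beta^\ell:\beta>0)$.

## 3. Purity and Koszulity

### Factorizable sheaves

For $\gamma=\sum n_i\alpha_i$ with $n_i\ge0$, let $\mathbb A^\gamma$ be the affine space of tuples $f=(f_i)$ of monic polynomials of degrees $n_i$. Its dimension is $|\gamma|=\sum n_i$, and its origin is $(t^{n_i})$.

For an invertible function $g$, let $\mathcal K(g)$ be the pullback under $g$ of the rank one local system on $\mathbb G_m$ with monodromy $\zeta$. For $\lambda\in X$ put
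$$g_{\lambda,\gamma}=\prod_i f_i(0)^{-2(\lambda,\alpha_i)}\prod_i\operatorname{disc}(f_i)^{(\alpha_i,\alpha_i)}\prod_{i<j}\operatorname{Res}(f_i,f_j)^{2(\alpha_i,\alpha_j)}.$$
Let $\mathcal I_{\lambda,\gamma}$ be the intermediate extension of $\mathcal K(g_{\lambda,\gamma})\otimes\mathrm{sgn}$ from the locus where all roots are distinct and nonzero.

Consider the pairs $(f,f')\in\mathbb A^\beta\times\mathbb A^\gamma$ such that the roots of $f$ avoid $0$ and the roots of $f'$. On this locus the multiplication map $m$ is étale, and $\kappa=\prod_{i,j}\operatorname{Res}(f_i,f'_j)^{2(\alpha_i,\alpha_j)}$ is invertible. A *factorizable sheaf with weights $\le\lambda$* is a family of perverse sheaves $\mathcal M_\gamma$ on $\mathbb A^\gamma$ with associative isomorphisms
$$m^*\mathcal M_{\beta+\gamma}\cong(\mathcal I_{\lambda,\beta}\boxtimes\mathcal M_\gamma)\otimes\mathcal K(\kappa).$$
The family $(\mathcal I_{\lambda,\gamma})_\gamma$ is the basic example, and associativity refers to its isomorphisms. Direct image under multiplication by powers of $t$ lets one increase $\lambda$. We pass to the limit and take the direct sum over $X/Q$.

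**Factorizable sheaf theorem.** *The category $\mathcal C$ is equivalent to the category of factorizable sheaves of finite length. Let $j$ be the inclusion of $\{\prod f_i(0)\ne0\}$. Then $L(\lambda)$, $Z(\lambda)$ and $Z'(\lambda)$ correspond to*
$$(\mathcal I_{\lambda,\gamma})_\gamma,\qquad (j_!j^*\mathcal I_{\lambda,\gamma})_\gamma,\qquad (j_*j^*\mathcal I_{\lambda,\gamma})_\gamma .$$

This is due to Bezrukavnikov, Finkelberg and Schechtman [BFS, III.17.1] under restrictions on $\ell$. The general case is in Gaitsgory and Lysenko [GL, §§0.4, 5, 29]. They use a gerbe, which we have trivialized on each affine space $\mathbb A^\gamma$. The convention $\zeta$ versus $\zeta^{-1}$ plays no role below.

### The Frobenius action

Identify the coefficient field with $\overline{\mathbb Q}_s$ for a prime $s$. The local systems above have finite monodromy, and the comparison functor from étale to classical constructible complexes is fully faithful [BBD, §6.1]. We may therefore regard finite length factorizable sheaves as étale sheaves.

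The spaces, the sheaves $\mathcal I_{\lambda,\gamma}$ and $\mathcal K(\kappa)$, and the isomorphisms between them are defined over $K=\mathbb Q(\mu_{2\ell})$. Choose a prime $p\equiv1\pmod{2\ell}$ with $p\ne s$. Choose $\sigma\in\operatorname{Aut}(\mathbb C/K)$ restricting on $\overline K$ to a geometric Frobenius element above $p$.

Normalize the action of $\sigma$ on $\mathcal I_{\lambda,\gamma}$ by the factor $p^{-|\gamma|/2}$. This respects factorization because $|\gamma|$ is additive. Transport of structure now gives a linear autoequivalence $\sigma$ of $\mathcal C$. The objects and maps $Z(\lambda)\to L(\lambda)\to Z'(\lambda)$ are equivariant for it.

A space with a $\sigma$-action is *pure of weight $a$* if all eigenvalues have absolute value $p^{a/2}$.

**Lemma 1.** *Let $i$ be the inclusion of the origin. Then $H^a(i^*\mathcal I_{\lambda,\gamma})$ and $H^a(i^!\mathcal I_{\lambda,\gamma})$ are pure of weight $a$.*

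*Proof.* We may assume $n=|\gamma|>0$. Ordering the roots gives a finite map $\mathbb A^n\to\mathbb A^\gamma$. Blow up the flats of the arrangement $\{t_a=0\},\{t_a=t_b\}$ in order of increasing dimension. We obtain a proper map $\pi:\widetilde{\mathbb A}\to\mathbb A^\gamma$.

The space $\widetilde{\mathbb A}$ is a line bundle over the projective variety $D=\pi^{-1}(0)_{\rm red}$. Both are smooth over $\mathbb Z$, and their boundaries have relative normal crossings.

Let $\mathcal L$ be the pulled-back local system. Let $j':V\to\widetilde{\mathbb A}$ be the complement of the boundary components around which it has nontrivial monodromy. Then $\mathcal L$ extends to $V$. Since it has rank one, its intersection complex is
$$\mathcal J=j'_!\mathcal L[n]=Rj'_*\mathcal L[n].$$

By the decomposition theorem, the perverse spectral sequence for $i^*R\pi_*\mathcal J$ degenerates, and $\mathcal I_{\lambda,\gamma}$ is a canonical summand of ${}^pH^0(R\pi_*\mathcal J)$. So, before normalization, $H^a(i^*\mathcal I_{\lambda,\gamma})$ is a $\sigma$-subquotient of $H^a(D,\mathcal J|_D)$.

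This group vanishes if the monodromy around $D$ is nontrivial. Otherwise it equals
$$H_c^{a+n}(D\cap V,\mathcal L)=H^{a+n}(D\cap V,\mathcal L).$$
The sheaf $\mathcal L$ is tame at $p$, so these groups commute with reduction modulo $p$. By Deligne [De], the left side has weights $\le a+n$ and the right side has weights $\ge a+n$. After normalization the weight is $a$.

The assertion for $i^!$ follows by Verdier duality from the same argument for the dual local system. ∎

**Proposition 2.** *The space $\operatorname{Ext}^a_{\mathcal C}(L(\lambda),L(\nu))$ is pure of weight $a$. The category $\mathcal C$ is Koszul.*

*Proof.* We follow the method of [BGS]. For $M$ with weights $\le\lambda$, let $i_\mu^*M$ be the stalk of $\mathcal M_{\lambda-\mu}$ at the origin. Then $i_\mu^*Z(\lambda)=\delta_{\lambda\mu}\mathbb C$.

Hence the natural map $\operatorname{Hom}(M,Z'(\mu))\to H^0(i_\mu^*M)^*$ is bijective for $Z$-filtered $M$, and the other stalk cohomology of such $M$ vanishes. This applies to projectives. By this argument and its dual, there are natural, hence equivariant, isomorphisms
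$$\operatorname{Ext}^a(M,Z'(\mu))=H^{-a}(i^*_\mu M)^*,\qquad \operatorname{Ext}^a(Z(\mu),M)=H^a(i^!_\mu M).$$
For simple $M$, both are pure of weight $a$ by Lemma 1.

Fix a total order on $X$ refining dominance. A projective $P$ has a canonical finite filtration with pieces $Z(\mu)\otimes\operatorname{Hom}(P,Z'(\mu))^*$. Apply this to a projective resolution of $L(\lambda)$, and map it into an injective resolution of $L(\nu)$. We get a $\sigma$-equivariant spectral sequence, finite in each total degree:
$$\bigoplus_\mu\bigoplus_{b+c=a}\operatorname{Ext}^b(L(\lambda),Z'(\mu))\otimes\operatorname{Ext}^c(Z(\mu),L(\nu))\Longrightarrow\operatorname{Ext}^a(L(\lambda),L(\nu)).$$
This proves purity.

Lift the isomorphisms $\sigma L(\lambda)\cong L(\lambda)$ to the projective covers $P(\lambda)$. Then $\sigma$ acts on the algebra $\bigoplus\operatorname{Hom}(P(\lambda),P(\nu))$, fixing the idempotents. Grade this algebra by minus the weight.

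The quotient $\operatorname{rad}/\operatorname{rad}^2$ is dual to $\operatorname{Ext}^1$, so it lies in degree 1. Hence $\operatorname{rad}^j/\operatorname{rad}^{j+1}$ lies in degree $j$. Purity of $\operatorname{Ext}^a$ is then the Koszul condition. ∎

Let $L$ be the sum of the simple modules in the principal block of $u$, and put $\mathcal E=\operatorname{Ext}^\bullet_u(L,L)$. The next result is an instance of the duality between self-injective and regular Koszul algebras [MV].

**Proposition 3.** *There is an $n$ such that all indecomposable projectives in the principal block have Loewy length $n+1$. The graded global dimension of $\mathcal E$ is $n$, and*
$$\operatorname{Ext}^j_{\mathcal E}(\mathcal E^0,\mathcal E)=0\quad(j\ne n).$$
*For $j=n$ this group is the sum of all simple graded right $\mathcal E$-modules, up to shifts.*

*Proof.* Let $n_\lambda$ be the top degree of $P(\lambda)$. The part in that degree is the simple socle.

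Suppose $\operatorname{Ext}^1(L(\lambda),L(\nu))\neq0$. Then there is a nonzero map $P(\nu)\to P(\lambda)$ of degree one, and its image contains the socle. The map is not injective, since $P(\nu)$ is an injective object, so it kills the socle of $P(\nu)$. Hence $n_\lambda-1<n_\nu$. By duality $n_\lambda=n_\nu$. This proves the first assertion.

Let $P=P(\lambda)$ lie in the principal block, with radical layers $P_0,\dots,P_n$. The layer $P_j$ has weight $-j$. For a simple object $S$, this filtration gives spectral sequences converging to $\operatorname{Ext}^\bullet(P,S)$ and $\operatorname{Ext}^\bullet(S,P)$. By Proposition 2, the source and target of $d_r$ have different weights unless $r=1$. Both abutments are concentrated in degree zero.

Sum over $S$ and use (Q3). We get exact sequences
$$0\to\operatorname{Ext}_u^\bullet(P_n,L)\to\cdots\to\operatorname{Ext}_u^\bullet(P_0,L)\to\operatorname{Hom}_u(P,L)\to0,$$
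$$0\to\operatorname{Ext}_u^\bullet(L,P_0)\to\cdots\to\operatorname{Ext}_u^\bullet(L,P_n)\to\operatorname{Hom}_u(L,P)\to0.$$
The first is a projective resolution of a simple left $\mathcal E$-module. Applying $\operatorname{Hom}_{\mathcal E}(-,\mathcal E)$ to that resolution gives the second, up to signs. Every simple module occurs as the top of some $P$ and as the socle of some $P$. The remaining assertions follow. ∎

## 4. A finite map to the nilpotent cone

**Proposition 4.** *There is a $G$-map $\mathfrak g^*\to A^2$ such that $A$ and $\mathcal E$ are finitely generated modules over $S(\mathfrak g^*)$.*

*Proof. Step 1: the map.* $U$-modules are comodules over the quantum coordinate algebra, which is flat in $q$. Put $q=\zeta(1+\epsilon)$ with $\epsilon^2=0$. The obstruction to lifting a finite-dimensional module $M$ is a class $o_M\in\operatorname{Ext}^2_U(M,M)$, natural in $M$. Since the deformation is one of Hopf algebras,
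$$o_{M\otimes N}=o_M\otimes1+1\otimes o_N.$$
By (Q2), $o_{V^{\rm Fr}}\in(\operatorname{End}V\otimes A^2)^G$. These classes form an $A^2$-valued derivation of the forgetful functor on $G$-modules. By Tannaka duality they come from an element of $(\mathfrak g\otimes A^2)^G$. This is the required map.

*Step 2: restriction to the Borel part.* For a $U^{\ge}$-module $M$, put
$$\mathsf H^\bullet(M)=\operatorname{Ext}^\bullet_{U^{\ge}}(\mathbb C,M\otimes\mathbb C[B]^{\rm Fr})=\bigoplus_{\nu\in Y}H^\bullet(u^+,M)_{\ell\nu}.$$
The second equality is Shapiro's lemma. Products of weight vectors agree with Yoneda products over $u^+$ up to nonzero scalars. Restriction gives a $B$-equivariant algebra map $A\to\mathsf H^\bullet(\mathbb C)$, and hence a $B$-map $\phi:\mathfrak g^*\to\mathsf H^2(\mathbb C)$.

By (Q4) and the five-term exact sequence, the kernel $\Xi$ of $H^2(u^+,\mathbb C)\to H^2(\mathcal U^+,\mathbb C)$ has a basis $\xi_\beta$ dual to the relations $E_\beta^\ell$. The class $\xi_\beta$ has weight $-\ell\beta$. We claim that $\operatorname{im}\phi=\Xi$.

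The map $\mathcal U^+\to U$ deforms with $q$. The module $V^{\rm Fr}$ is trivial over $\mathcal U^+$, so it lifts there. Thus its obstruction vanishes on $\mathcal U^+$, and $\operatorname{im}\phi\subset\Xi$.

Now take $V=\mathfrak g$. On the divided powers of $E_i$, the obstruction cocycle is the $\epsilon$-derivative of the multiplication, acting on $V^{\rm Fr}$. We have
$$E_i\,E_i^{(\ell-1)}=[\ell]_{q_i}E_i^{(\ell)},$$
and $[\ell]_{q_i}$ has a simple zero at $\zeta$. So the cocycle is nonzero on the pair $(E_i,E_i^{(\ell-1)})$. Every coboundary vanishes on this pair, since both elements act by zero and their product at $\zeta$ is zero. Hence $\phi(\mathfrak g^*_{-\alpha_i})\ne0$.

For every $\beta>0$, the $B$-submodule generated by $\mathfrak g^*_{-\beta}$ contains some $\mathfrak g^*_{-\alpha_i}$. Therefore $\phi(\mathfrak g^*_{-\beta})\neq0$, which proves the claim.

*Step 3: finiteness for the Borel part.* We use Gulliksen's argument [Gu]. By Step 2 the $\xi_\beta$ commute up to scalars, so they generate a Noetherian algebra $\Sigma$. Pass from $\mathcal U^+$ to $u^+$ by killing the regular normal elements $z=E_\beta^\ell$ one at a time. The algebra $\Sigma$ acts by inflation on the cohomology of each intermediate ring.

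Each step $C\to C/(z)$ has a change-of-rings exact sequence
$$H^{\bullet-2}(C/(z),\mathbb C)\xrightarrow{\ \xi_\beta\ }H^\bullet(C/(z),\mathbb C)\to H^\bullet(C,\mathbb C).$$
The space $H^\bullet(\mathcal U^+,\mathbb C)$ is finite-dimensional. By induction and the graded Nakayama lemma, $H^\bullet(u^+,\mathbb C)$ is finitely generated over $\Sigma$. Any finite-dimensional $M$ is filtered by one-dimensional modules, so $\mathsf H^\bullet(M)$ is finitely generated over $S(\mathfrak g^*)$.

*Step 4: induction.* Let $M$ be a finite-dimensional $U$-module. By (Q1) and (Q2),
$$H^\bullet(u,M)=\operatorname{Ext}^\bullet_{U^{\ge}}(\mathbb C,M\otimes\mathbb C[G]^{\rm Fr}).$$
As in [GK], the Hochschild–Serre spectral sequence becomes a spectral sequence of $S(\mathfrak g^*)$-modules
$$R^a\operatorname{ind}_B^G\mathsf H^b(M)\Longrightarrow H^{a+b}(u,M).$$
By Step 3, the left side is the cohomology of a coherent sheaf on $G\times^B\mathfrak g$, which is proper over $\mathfrak g$. So $H^\bullet(u,M)$ is finitely generated.

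Finally, choose a finite-dimensional $U$-module $N$ whose restriction has $L$ as a summand, and take $M=N\otimes N^*$. ∎

## 5. The cohomology ring is the function ring of an orbit cover

**Proposition 5.** *We have $A^{\rm odd}=0$ and $A=\mathbb C[\widetilde{\mathbb O}]$, where $\widetilde{\mathbb O}$ is a connected finite $G$-equivariant cover of a nilpotent orbit $\mathbb O$.*

*Proof.* The ring theory here follows Brown and Hajarnavis [BH]. By Proposition 4 and Noether normalization, $\mathcal E$ is finite over a central graded polynomial subring $R\subset A$. Let $\mathfrak m$ be the irrelevant ideal of $R$, and $F$ its fraction field.

*$\mathcal E$ is free over $R$.* Since $\mathcal E$ is module-finite,
$$H^j_{\mathfrak m}(\mathcal E)=\varinjlim_a\operatorname{Ext}^j_{\mathcal E}(\mathcal E/\mathfrak m^a\mathcal E,\mathcal E).$$
By Proposition 3 this vanishes for $j\ne n$. So $\mathcal E$ is a maximal Cohen–Macaulay $R$-module. It is therefore free, and $\dim R=n$.

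*$\mathcal E_F=\mathcal E\otimes_RF$ is semisimple.* Let $M$ be a finitely generated graded $\mathcal E$-module that is free over $R$. The generators of $R$ form an $M$-regular sequence annihilating $\mathcal E^0$. Hence $\operatorname{Ext}^j_{\mathcal E}(\mathcal E^0,M)=0$ for $j<n$. By Proposition 3,
$$\operatorname{Tor}_1^{\mathcal E}\big(\operatorname{Ext}^n_{\mathcal E}(\mathcal E^0,\mathcal E),M\big)=\operatorname{Ext}^{n-1}_{\mathcal E}(\mathcal E^0,M)=0.$$
All simple right modules occur on the left, so $M$ is projective.

Taking $M=\operatorname{Hom}_R(\mathcal E,R)$ shows that $\mathcal E_F$ is self-injective. The largest nilpotent ideal $J$ of $\mathcal E$ is graded, so $\mathcal E/J$ has finite projective dimension. Hence $\mathcal E_F/\operatorname{rad}\mathcal E_F$ has finite projective dimension too. Over a self-injective algebra it is then projective, so $\mathcal E_F$ is semisimple.

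*Conclusion.* We have $A=\varepsilon\mathcal E\varepsilon$, where $\varepsilon$ is the idempotent of the trivial module. So $A$ is free over $R$ and $A\otimes_RF$ is semisimple. Thus $A$ has no nonzero nilpotent ideal. An odd element has square zero and generates a nilpotent ideal, so $A^{\rm odd}=0$. It follows that $A$ is commutative, reduced and Cohen–Macaulay of pure dimension $n$.

Since $A^G=\mathbb C$, the finite $G$-map $\operatorname{Spec}A\to\mathfrak g$ lands in $\mathcal N$. So $\operatorname{Spec}A$ has finitely many orbits. Each is a finite cover of a nilpotent orbit and hence has even dimension.

The union $\widetilde{\mathbb O}$ of the $n$-dimensional orbits is therefore open, with complement of codimension at least two. By the Cohen–Macaulay property, $A=\mathbb C[\widetilde{\mathbb O}]$. Since $A^0=\mathbb C$, the ring $A$ has no nontrivial idempotents. So $\widetilde{\mathbb O}$ is a single orbit. ∎

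## 6. Identifying the cover

Let $Z_G$ be the centre of $G$, and let $k$ be the degree of $\widetilde{\mathbb O}/Z_G\to\mathbb O$. For $\lambda\in X\otimes\mathbb Q$, the group
$$W_\lambda=\{w\in W:\lambda-w\lambda\in Q\}$$
is generated by the reflections in the roots with $\langle\lambda,\alpha^\vee\rangle\in\mathbb Z$. Define the virtual character
$$\Theta(\lambda)=\sum_{w\in W_\lambda}\operatorname{sgn}(w)\operatorname{Ind}_T^G(\lambda-w\lambda).$$
It depends only on the $W$-orbit of $\lambda$. We use three known results.

**(N1)** [Vo, Be]. A class in the equivariant K-group of a closed $G$-stable subset of $\mathcal N$ is determined by its virtual $G$-character. So the character determines the multiplicities along the open orbits of that subset. For an actual module it determines the support. The characters $\operatorname{Ind}_T^G(\nu)$ with $\nu$ dominant are linearly independent.

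**(N2)** Let $J_\ell\subset U(\mathfrak g)$ be the maximal ideal with infinitesimal character $\rho/\ell$. Then $U(\mathfrak g)/J_\ell$ has character $\Theta(\rho/\ell)$. This follows from the Bernstein–Gelfand correspondence and the character formula for a regular dominant highest weight [Ja, Kap. 6].

For $\ell$ prime to the lacing number, the associated variety of $J_\ell$ is $\overline{\mathbb O(\ell)}$. This is the main theorem of [AEM]. In simply laced types it also follows from the cell theorem of [SYZ, §4.2] together with [Jo].

**(N3)** Let $P$ be a parabolic subgroup with Levi factor $G_0$ and nilradical $\mathfrak u$. Let $\mathbb O_0$ be a nilpotent $G_0$-orbit, and consider the induction map
$$G\times^P(\operatorname{Spec}\mathbb C[\mathbb O_0]\times\mathfrak u)\to\mathcal N.$$
By Bott's theorem, the derived direct image of the structure sheaf has character $\operatorname{Ind}_{G_0}^G\mathbb C[\mathbb O_0]$. Its multiplicity along the induced orbit is the degree of the map. For $x$ in that orbit, the centralizer $G_x$ is transitive on the fibre over $x$ [LS].

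**Lemma 6.** *We have $\mathbb O=\mathbb O(\ell)$. For every regular dominant $\xi\in X$, the character $\Theta(\xi/\ell)$ comes from a class on $\overline{\mathbb O}$ whose multiplicity along $\mathbb O$ is divisible by $k$.*

*Proof.* Put $M=\Delta(\xi-\rho)$. By (Q1), the Euler characteristic of $\operatorname{Ext}^\bullet_U(M,M\otimes V^{\rm Fr})$ is the coefficient of $\operatorname{ch}M$ when $\operatorname{ch}M\cdot\operatorname{ch}V^{\rm Fr}$ is expanded in Weyl characters. This coefficient is $\sum_w\operatorname{sgn}(w)\dim (V^{\rm Fr})_{\xi-w\xi}$. By (Q2) and the symmetry $w\mapsto w^{-1}$,
$$\sum_a(-1)^a\operatorname{Ext}^a_u(M,M)=\sum_{w:\ \xi-w\xi\in\ell Y}\operatorname{sgn}(w)\operatorname{Ind}_T^G\Big(\frac{\xi-w\xi}{\ell}\Big).\tag{1}$$

The $Z_G$-invariant part of (1) is $\Theta(\xi/\ell)$. It is a difference of finitely generated modules over the domain $A^{Z_G}$, which has degree $k$ over $\mathbb C[\overline{\mathbb O}]$. This gives the divisibility.

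For $\xi=\rho$, odd vanishing shows that $A^{Z_G}$ has character $\Theta(\rho/\ell)$. By (N1) and (N2), $\mathbb O=\mathbb O(\ell)$. ∎

**Lemma 7.** *Let $\mathbf p$ be the partition of a nilpotent orbit in $\mathfrak{sp}_N$, or of an orbit with an odd part in $\mathfrak{so}_N$. Add 2 to its first $b$ parts, padding with zeros if needed. If the result $\mathbf p'$ is again symplectic, respectively orthogonal, then induction with the zero orbit of $GL_b$ is birational.*

*Proof.* The induced orbit has partition $\mathbf p'$ [CM, §7.3]. For $x$ in it, put $F_x=\ker x\cap\operatorname{im}x^{p'_b-1}$. This subspace is isotropic of dimension $b$, and $x$ has type $\mathbf p$ on $F_x^\perp/F_x$. So $F_x$ is a $G_x$-fixed point of the fibre over $x$. By (N3) it is the whole fibre. ∎

**Proposition 8.** *We have $k=1$.*

*Proof.* The orbits $\mathbb O(\ell)$ are listed in [SYZ, §2.1], and their component groups in [CM, §§6.1, 8.4].

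*(a) Even orbits.* Let $h$ be the dominant semisimple element of an $\mathfrak{sl}_2$-triple for $\mathbb O(\ell)$. The bound $\mathrm{cl}\le\ell$ says that $|\alpha(h)/2|\le\ell-1$ for all roots $\alpha$.

Let $r$ be the lacing number, which is prime to $\ell$. Define a dominant weight $\eta\in X$ by $(\eta,\alpha)=r\,\alpha(h)/2$. By the bound, $\ell$ divides $\langle\eta,\alpha^\vee\rangle$ exactly when $\alpha(h)=0$.

Take $\xi=\eta+\ell\rho$. Then $W_{\xi/\ell}$ is the Weyl group of the centralizer $G_h$, and it fixes $\eta$. Weyl's character formula gives $\Theta(\xi/\ell)=\operatorname{Ind}_{G_h}^G\mathbb C$. The corresponding induction map is the Jacobson–Morozov resolution, which is birational. By Lemma 6, $k$ divides 1.

This covers types $B$ and $D$ with $\ell$ odd, where all parts of the partition are odd. It also covers $G_2$.

*(b) Connected centralizers.* If centralizers in the adjoint group are connected, there is no nontrivial equivariant cover. This covers type $A$ and all the remaining exceptional orbits:

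- $F_4$: $\tilde A_2+A_1$.
- $E_6$: $3A_1$, $2A_2+A_1$, $A_4+A_1$.
- $E_7$: $4A_1$, $2A_2+A_1$.
- $E_8$: $4A_1$, $2A_2+2A_1$, $2A_3$, $A_4+A_3$, $A_6+A_1$, $A_7$.

It also covers $\ell=2$ in type $D_c$ with $c\ge4$. There the partition is $(3,2^{c-2},1)$ for even $c$ and $(3,2^{c-3},1^3)$ for odd $c$.

*(c) Type $C_N$ with $\ell$ odd.* Let $b_j$ count the integers in $[-N,N]$ congruent to $j$ modulo $\ell$. Write $b_0=2c+1$. Then $b_j\ge2c$ for all $j$.

Sort the coordinates of $\rho/\ell=(N,\dots,1)/\ell$ by their classes modulo $\mathbb Z$, up to sign. We obtain $(c,\dots,1)$ and one progression of step 1 and length $b_j$ for each $0<j<\ell/2$. Thus
$$\Theta(\rho/\ell)=\operatorname{Ind}_{G_0}^G\mathbb C,\qquad G_0=Sp_{2c}\times\prod_{0<j<\ell/2}GL_{b_j}.$$

Induce in stages, starting from the partition $(1^{2c})$. Each stage raises all $2c$ odd parts together, so the partition stays symplectic. By Lemma 7 the induction is birational, and $k=1$.

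*(d) Type $D_N$ with $\ell$ even and $\mathbb O(\ell)$ not even.* The partition begins with $(\ell+1,\ell,\ell)$, so $2N-1>3\ell$.

Let $b_j$ count the integers in $[1-N,N-1]$ congruent to $j$ modulo $\ell$. These numbers differ by at most one, while $b_0$ is odd and $b_{\ell/2}$ is even. Hence $\{b_0,b_{\ell/2}\}=\{c-1,c\}$ for some $c\ge4$, and every $b_j$ lies in $\{c-1,c\}$.

The coordinates of $\rho/\ell$ that lie in $\frac12\mathbb Z$ form $\rho_{D_c}/2$. The others form progressions as in (c). Let $\mathbb O_0$ be the orbit $\mathbb O(2)$ of $D_c$. By (b), $\mathbb C[\mathbb O_0]$ has character $\Theta(\rho_{D_c}/2)$. Therefore
$$\Theta(\rho/\ell)=\operatorname{Ind}_{G_0}^G\mathbb C[\mathbb O_0],\qquad \operatorname{Lie}G_0=\mathfrak{so}_{2c}\times\prod_{0<j<\ell/2}\mathfrak{gl}_{b_j}.$$

The even parts of $\mathbb O_0$ are equal and lie among its first $c-1$ parts, and $\mathbb O_0$ has at least $c$ parts. So each stage raises all even parts together and creates no new ones. By Lemma 7, $k=1$. ∎

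**Proof of Theorems A and B.** Propositions 2, 3 and 5 and Lemma 6 give Theorem B, since $n=\dim\widetilde{\mathbb O}$. In setting (E) the centre is trivial, so Proposition 8 gives Theorem A.

In setting (O), the cover $\widetilde{\mathbb O}\to\mathbb O(\ell)$ is Galois with group the image of $Z_G$. Its degree is the number of classes in $X/Q$ that occur in $A$.

Apply (1) with $\xi=\rho$. The elements $w$ contributing to a given class form either the empty set or a coset of $W_{\rho/\ell}$. On such a coset, $|\rho-w\rho|$ has a unique maximum, because $\rho$ is regular. The corresponding term cannot cancel. So the classes that occur are exactly
$$\Gamma=\{(\rho-w\rho)/\ell\bmod Q\ :\ \rho-w\rho\in\ell X\}.$$
This group is killed by the odd number $\ell$. It is therefore trivial outside types $A$ and $E_6$.

For $\mathfrak{sl}_N$, the group $\Gamma$ consists of the translations of $\mathbb Z/\ell$ that preserve the multiset of residues of $0,\dots,N-1$. It has order $\ell$ if $\ell\mid N$, and is trivial otherwise.

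For $E_6$, a nontrivial $\Gamma$ requires $3\mid\ell$. The group $\Gamma$ consists of the rotations preserving the Kac diagram of the dominant translate of $\ell\Lambda_0+\rho$; see [SYZ, §4.2].

- For $\ell=3$, the branch node has label 1 and all other nodes have label 0.
- For $\ell=9$, the branch node has label 0 and all other nodes have label 1.
- For $\ell\ge15$, the affine node has label $\ell-11$ and all other nodes have label 1.

So $|\Gamma|=3$ exactly for $\ell=3,9$.

Finally, the fundamental groups of the orbits $(\ell^{N/\ell})$, $2A_2+A_1$ and $E_6(a_1)$ have orders $\ell$, $3$ and $3$ [CM]. Hence these covers are universal. ∎
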